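# Controlling the false discovery rate via zero-noise extrapolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** With more variables than observations, existing guarantees on the false discovery rate (FDR) in the full linear model rest on a model for the covariates, on very sparse coefficients or on strong signals. We show that none of these is needed when $p$ is proportional to $n$. We construct a filter that controls the FDR in finite samples, for a fixed design and an unknown noise level, at every coefficient vector that $\ell_1$ minimization would recover stably from noiseless data. The sparsity may be proportional to $n$, and the amplitudes are arbitrary. This guarantee is asymptotically free: at almost every noise level and target FDR, a single procedure attains the power of the Bayes oracle. For Gaussian designs, the result covers the whole region below the Donoho–Tanner curve. The main tool is a dimension-free deconvolution theorem: the output of any fixed number of bounded linear maps and coordinatewise Lipschitz operations, applied to a Gaussian mean, can be estimated with arbitrarily small bias from one observation. Our constants are very large, and we show that no polynomial rate is possible.

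## 1. Introduction

The knockoff filter of Barber and Candès [3] controls the FDR in the linear model without any assumption on how the covariates arose, provided there are more observations than variables. Their paper closes by asking for a powerful method when $p>n$. We show that such a method exists when the sample size, the number of variables and the number of signals are of the same order.

### 1.1 Variable selection with a fixed design and $p>n$

We observe
$$y=X\beta+\sigma z,\qquad z\sim\mathcal N(0,I_n),\tag{1.1}$$
where $X\in\mathbb R^{n\times p}$ is known, $n<p$, and $\beta$ and $\sigma>0$ are unknown. We choose the units of $\beta$ so that $\|X\|_{\rm op}\le1$. For $S\subset\{1,\dots,p\}$ and $\varepsilon\ge0$, let
$$\mathsf{TD}_\varepsilon(S)=\#\{j\in S:|\beta_j|>\varepsilon\sigma\}.$$
Thus $\mathsf{TD}_0$ counts true discoveries. The false discovery and true positive proportions of a selected set $\hat S$ are
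$$\mathsf{FDP}=\frac{|\hat S|-\mathsf{TD}_0(\hat S)}{|\hat S|\vee1},\qquad \mathsf{TPP}=\frac{\mathsf{TD}_0(\hat S)}{\|\beta\|_0\vee1},$$
and $\mathsf{FDR}=\mathbb E[\mathsf{FDP}]$, with $X$ and $\beta$ held fixed.

Since $X$ has a kernel, some condition is needed to identify $\beta$. Write $|v|_2=\|v\|_2/\sqrt p$ and $|v|_1=\|v\|_1/p$.

**Definition 1 (Stability).** For $C\ge1$, we write $\beta\in\mathcal B(X,C)$ if $\|X\|_{\rm op}\le1$, $\|\beta\|_0\le n-p/C$, and
$$|b-\beta|_2\le C\big\{|X(b-\beta)|_2+(|b|_1-|\beta|_1)_+\big\}\quad\text{for all }b\in\mathbb R^p.\tag{1.2}$$

This says that $\ell_1$ minimization would find $\beta$ from the noiseless vector $X\beta$ and would tolerate small errors. It is implied by the usual conditions of compressed sensing (Section 2.1), and it does not involve the signal-to-noise ratio. With a linear number of coefficients of order $\sigma$, we cannot estimate $\beta$ consistently, and screening discards many signals.

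### 1.2 The extrapolation filter

Fix $C$, a tolerance $\varepsilon\in(0,1)$ and a level $q\in(0,1)$. The method has three steps, whose statistics are constructed in Section 2.

*Step 1: Split the response.* We compute a rough scale $U$, which lies between $\sigma$ and $C_1\sigma$ with high probability, and an accurate lower estimate $\hat\sigma^2$ of $\sigma^2$. Here $C_1$ depends only on $C$. Draw $w\sim\mathcal N(0,I_n)$. For each power of two $\tau$ in $[\varepsilon U/(2C_1),\varepsilon U]$, set
$$y_\tau=y+\tau w,\qquad y'_\tau=y-(\hat\sigma^2/\tau)\,w.\tag{1.3}$$

*Step 2: Propose models.* Apply any rule to $(X,y_\tau)$ to obtain a list of candidate sets. The list may come from the Lasso, from a posterior distribution or from a method about which nothing is known.

*Step 3: Count the true discoveries in each model.* From $y'_\tau$ we compute statistics $W_1,\dots,W_p$ and put
$$\widehat{\mathsf{TD}}_\tau(S)=\sum_{j\in S}W_j-\varepsilon p/2.\tag{1.4}$$

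Let $c=c(C,\varepsilon)$ be the constant in Theorem 1, and let $\alpha=e^{-cp}/c$.

**Definition 2 (Extrapolation filter).** A candidate $S$ proposed from $y_\tau$ *passes* if $\widehat{\mathsf{TD}}_\tau(S)\ge(1-q+\alpha)|S|$. Select a passing candidate with the largest value of $\widehat{\mathsf{TD}}_\tau$. Select nothing if no candidate passes or if $\alpha\ge q$.

**Theorem 1.** *For every $C$ and $\varepsilon$ there is $c>0$ with the following property. Take any $n<p$, any design $X$, any $\beta\in\mathcal B(X,C)$, any $\sigma>0$ and any rule proposing at most $e^{cp}$ sets. With probability at least $1-\alpha$:*

(a) *for every $\tau$ and every set $S$ proposed from $y_\tau$,*
$$\mathsf{TD}_\varepsilon(S)-\varepsilon p\ \le\ \widehat{\mathsf{TD}}_\tau(S)\ \le\ \mathsf{TD}_0(S);\tag{1.5}$$

(b) *$(1-\varepsilon)\sigma^2\le\hat\sigma^2\le\sigma^2$, and the values of $\tau$ include $\tau_*$, the largest power of two not exceeding $\varepsilon\sigma$.*

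*In particular, the extrapolation filter has $\mathsf{FDR}\le q$.*

So the number of true discoveries made by any method can be estimated, at the price of multiplying the noise variance that it sees by at most $1+\varepsilon^2$. Our second result turns this into optimal power.

Let $p\to\infty$. Let the $\beta_j$ be i.i.d. from a fixed law $\pi\ne\delta_0$ with finite variance. Let $X$ be deterministic, or random and independent of $(\beta,z)$. We call this sequence of models *$C$-stable* if $\mathbb P\{\beta\in\mathcal B(X,C)\}\to1$. Its *oracle power* is
$$\Pi(\sigma,q)=\sup\big\{t:\text{some sequence of rules has }\mathbb P\{\mathsf{FDP}\le q,\ \mathsf{TPP}\ge t\}\to1\big\}.$$
These rules may be randomized, may know $\pi$, $\sigma$ and the law of $X$, and need to work in this one model only. Since $\Pi$ is monotone in each argument, it is continuous at almost every $(\sigma,q)$.

**Theorem 2.** *For every $C$ there are tolerances $\varepsilon_p$ and a proposal rule, using no knowledge of $\pi$, $\sigma$ or the law of $X$, for which the extrapolation filter has both of the following properties.*

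(a) *$\mathsf{FDR}\le q$ for all $n<p$, all $X$, all $\beta\in\mathcal B(X,C)$ and all $\sigma>0$.*

(b) *In every $C$-stable sequence of models, at every continuity point of $\Pi$,*
$$\mathsf{TPP}\ge\Pi(\sigma,q)-o_P(1).$$

The idea behind Step 3 is as follows. If we knew $X\beta$, a bounded number of soft-thresholding iterations would nearly recover $\beta$, and we could read off the counts. We only have the very noisy version $y'_\tau$. Nevertheless, Theorem 3 below shows that the outcome of the noiseless computation can be estimated with small bias. A single $W_j$ is too noisy to be useful, but sums of many of them concentrate.

These are results about what is possible. The constant $c$ in our proof is extremely small, so the filter selects nothing at practical sample sizes. The proposal rule in Theorem 2 is also not computationally efficient.

### 1.3 Outline of the paper

- Section 2 constructs the statistics and proves Theorem 1. It also shows that when $\sigma$ is known, FDR control needs only a quantitative form of identifiability.
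- Section 3 proves Theorem 2, shows that the error in (1.5) cannot be reduced by a power of $p$, and discusses other methods.
- Section 4 proves the extrapolation theorem, which is not specific to regression.
- Section 5 lists open problems.

## 2. Soft counts and FDR control

We repeatedly use the bound $\mathbb P\{|z|_2>2\}\le e^{-p/2}$ for $z\sim\mathcal N(0,I_n)$, and the inequality $|v|_1\le|v|_2$ for vectors of length at most $p$.

### 2.1 Stable recovery

We first record that standard conditions imply stability. The Donoho–Tanner curve [13, 2] is
$$\psi(\rho)=\min_{t\ge0}\big\{\rho(1+t^2)+(1-\rho)\,\mathbb E(|Z|-t)_+^2\big\},\qquad Z\sim\mathcal N(0,1).$$

**Lemma 1.** (a) *If $\|\beta\|_0<n$ and $\beta$ is the only minimizer of $\|b\|_1$ subject to $Xb=X\beta$, then $\beta\in\mathcal B(X,C)$ for some finite $C$.*

(b) *Let $K$ be a positive integer. If $\|Xh\|_2\ge\kappa_0\|h\|_2$ whenever $\|h\|_1\le4\sqrt K\|h\|_2$, then every $K$-sparse vector belongs to $\mathcal B(X,\max\{1/\kappa_0,p/K\})$.*

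(c) *Let $X$ have i.i.d. $\mathcal N(0,1/(9p))$ entries, let $n/p\to\delta<1$, and let $\rho=1-\pi(\{0\})$. If $\psi(\rho)<\delta$, the sequence of models is $C$-stable for some $C=C(\delta,\rho)$.*

*Proof.* Let $\mathcal D$ be the subdifferential of $\|\cdot\|_1$ at $\beta$. Put $D(h)=\max_{v\in\mathcal D}\langle v,h\rangle$, so that $D(h)\le\|\beta+h\|_1-\|\beta\|_1$, with equality for small $h$.

In (a), $\|Xh\|_2+D(h)_+$ is positive on the unit sphere, and compactness gives (1.2).

In (b), any $h$ outside the stated cone has $D(h)\ge\|h\|_1-2\sqrt K\|h\|_2\ge2\sqrt K\|h\|_2$, which gives (1.2). Also, any set of at most $16K$ columns is linearly independent, so $n\ge16K$.

For (c), condition on $\beta$ and let $A$ be the set of unit vectors with $D(h)\le\theta\sqrt p$. For $h\in A$ and $g\sim\mathcal N(0,I_p)$,
$$\langle g,h\rangle\le\operatorname{dist}(g,t\mathcal D)+t\theta\sqrt p.$$
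With the minimizing $t$, the Gaussian width $w(A)=\mathbb E\sup_{h\in A}\langle g,h\rangle$ is therefore at most $(\sqrt{\psi(\rho)}+t\theta+o_P(1))\sqrt p$. Gordon's theorem [17] says that a standard Gaussian $n\times p$ matrix $G$ satisfies $\inf_{h\in A}\|Gh\|_2\ge\sqrt{n-1}-w(A)-s$ with probability at least $1-e^{-s^2/2}$. For small $\theta$, this bounds $\|Xh\|_2$ below on $A$. Outside $A$, the term $D(h)$ gives (1.2). Finally, $\|X\|_{\rm op}\le1$ with probability tending to one, and $\rho\le\psi(\rho)<\delta$. ∎

Restricted isometry at linear sparsity also gives (1.2); see [15, Theorems 4.25 and 6.13].

We use two algorithms. The *pilot* $\hat b(x)$ is a measurable minimizer of $|x-Xb|_2+|b|_1/(2C)$, that is, a square-root Lasso [6]. The *decoder* starts at a vector $b_0$ and iterates
$$b_{i+1}=\operatorname{soft}_\lambda\big(b_i+X^\top(x-Xb_i)\big),\tag{2.1}$$
where $\operatorname{soft}_\lambda(t)=t-\max\{-\lambda,\min\{t,\lambda\}\}$ acts on each coordinate.

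**Lemma 2.** *Let $\beta\in\mathcal B(X,C)$ and $x\in\mathbb R^n$.*

(a) $|\hat b(x)-\beta|_2\le12C^2|x-X\beta|_2$.

(b) *If $|x-X\beta|_2\le\lambda$, $|b_0-\beta|_2\le R$ and $T\ge R^2/\lambda^2$, then $|b_T-\beta|_2$ and $|x-Xb_T|_2$ are both at most $8C^2\lambda$.*

*Proof.* For the vector $b$ under study, put $\Delta=|b-\beta|_2$ and $g=|b|_1-|\beta|_1\ge-\Delta$.

(a) Let $\zeta=|x-X\beta|_2$. Optimality gives $|X(b-\beta)|_2+g/(2C)\le2\zeta$. Hence $g\le4C\zeta$ and $|X(b-\beta)|_2\le2\zeta+\Delta/(2C)$. By (1.2), $\Delta\le2C\zeta+\Delta/2+4C^2\zeta$.

(b) Let $F(b)=\frac12|x-Xb|_2^2+\lambda|b|_1$. Since $\|X\|_{\rm op}\le1$, the proximal gradient inequality [5, Lemma 2.3] gives
$$F(b_{i+1})-F(b')\le\tfrac12\big(|b_i-b'|_2^2-|b_{i+1}-b'|_2^2\big)\quad\text{for every }b'.$$
Taking $b'=b_i$ shows that $F(b_i)$ is nonincreasing. Taking $b'=\beta$ and summing gives $F(b_T)-F(\beta)\le R^2/(2T)\le\lambda^2/2$. Thus $\frac12|x-Xb_T|_2^2+\lambda g\le\lambda^2$, and so
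$$g\le\lambda,\qquad |x-Xb_T|_2^2\le2\lambda(\lambda+\Delta).\tag{2.2}$$
Now (1.2) yields
$$\lambda+\Delta\le3C\lambda+C\sqrt{2\lambda(\lambda+\Delta)}\le3C\lambda+C^2\lambda+(\lambda+\Delta)/2.$$
Hence $\lambda+\Delta\le8C^2\lambda$. Finally, $|x-Xb_T|_2\le\lambda+\Delta$. ∎

### 2.2 The statistics $W_j$

**Definition 3 (Circuit).** A circuit of width $N$ starts from $g_0(x)=x$ and computes finitely many vectors $g_1(x),g_2(x),\dots$. All vectors have length at most $N$, and the last is the output $g(x)$. Each step has one of the forms
$$g_i=Ag_{i'}+Bg_{i''}+a\qquad\text{or}\qquad g_i=\varphi(g_{i'}),\qquad i',i''<i.$$
Here $A,B$ are matrices of operator norm at most one, $a$ is any vector, and $\varphi$ is a bounded Lipschitz function applied to each coordinate. The *type* of the circuit records the forms, the indices and the functions $\varphi$. It does not record the dimensions, the matrices or the vectors $a$.

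**Theorem 3 (Zero-noise extrapolation).** *For every type and every $\eta>0$ there is a nondecreasing function $L:[0,\infty)\to[1,\infty)$ with the following property. For every circuit $g$ of this type, of any width $N$, and every $s\ge0$, there is an $L(s)$-Lipschitz map $\hat g$ such that*
$$\sup_x\big\|\mathbb E\,\hat g(x+\sqrt s\,z)-g(x)\big\|_2\le\eta\sqrt N,$$
*where $z$ is a standard Gaussian vector.*

Lipschitz constants refer to Euclidean norms. The proof in Section 4 gives $\hat g$ by explicit Gaussian integrals, so it depends measurably on the parameters of the circuit. By Gaussian concentration, every fixed set $J$ of output coordinates satisfies
$$\mathbb P\Big\{\Big|\sum_{i\in J}\big(\hat g(x+\sqrt s\,z)-g(x)\big)_i\Big|>2\eta N\Big\}\le2\exp\Big(-\frac{\eta^2N}{2sL(s)^2}\Big).\tag{2.3}$$

We apply this to count large coordinates. Let $\chi_a(t)=\min\{|t|/a,1\}$. Call $\omega\in\mathbb R^{p+n}$ a *representation* of $x$ if $[X\ \ I_n]\,\omega=x$.

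**Lemma 3 (Soft counts).** *Fix $a,\theta\in(0,1]$ and $\bar s>0$, and put $\lambda=a\theta/(32C^2)$. There are $c=c(C,a,\theta,\bar s)>0$ and a randomized statistic $W(y',s)\in\mathbb R^{p+n}$ with the following property. Let $y'\sim\mathcal N(x,sI)$ with $x\in\mathbb R^n$ and $0<s\le\bar s$. Fix $\beta\in\mathcal B(X,C)$ and a set $J$ of coordinates. With probability at least $1-3e^{-cp}$:*

(a) *some representation $\omega$ of $x$ has $\big|\sum_{i\in J}W_i-\sum_{i\in J}\chi_a(\omega_i)\big|\le\theta p/2$;*

(b) *if $|x-X\beta|_2\le\lambda$, then $\big|\sum_{i\in J}W_i-\sum_{j\in J,\,j\le p}\chi_a(\beta_j)\big|\le\theta p$.*

*Proof.* With a fresh standard Gaussian $w'$, the vectors $y_\pm=y'\pm\sqrt s\,w'$ are independent $\mathcal N(x,2sI)$. Put
$$b_0=\hat b(y_+),\qquad R=12C^2(1+2\sqrt{2\bar s}),\qquad T=\lceil R^2/\lambda^2\rceil,$$
and condition on $y_+$. The decoder produces the representation $\omega=(b_T,\,x-Xb_T)$. Since $\|I-X^\top X\|_{\rm op}\le1$, the map $g(x)=\chi_a(\omega)$ is a circuit of width $2p$. Its type depends only on $(T,\lambda,a)$.

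Let $W=\hat g(y_-)$, where $\hat g$ comes from Theorem 3 with $\eta=\theta/8$ and variance $2s$. Then (a) follows from (2.3).

For (b), Lemma 2(a) gives $|b_0-\beta|_2\le R$ except with probability $e^{-p/2}$. Lemma 2(b) then gives $\|\omega-(\beta,0)\|_1\le16C^2\lambda p=a\theta p/2$. As $\chi_a$ is $(1/a)$-Lipschitz, (b) follows. ∎

### 2.3 The noise level

Lemma 3 needs the noise variance. We find it by removing more and more noise until what remains has a sparse representation. This cannot happen too early, by the next lemma.

**Lemma 4 (Noise is not sparse).** *There is $\kappa=\kappa(C)\in(0,1]$ such that, for all $\mu\in\mathbb R^n$ and $\vartheta>0$, the following holds with probability at least $1-e^{-p}$. Every representation of $\mu+\vartheta z$ has more than $n-p/(2C)$ entries exceeding $\kappa\vartheta$ in absolute value.*

*Proof.* Otherwise $\mu+\vartheta z$ is within distance $2\kappa\vartheta\sqrt p$ of the span of at most $n-p/(2C)$ columns of $[X\ \ I]$. There are at most $4^p$ such spans. For each, the squared distance divided by $\vartheta^2$ is a noncentral chi-square variable $Q$ with at least $p/(2C)$ degrees of freedom. Therefore
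$$\mathbb P\{Q\le4\kappa^2p\}\le e^p\,\mathbb Ee^{-Q/(4\kappa^2)}\le e^p\big(1+1/(2\kappa^2)\big)^{-p/(4C)}.$$
For small $\kappa$, a union bound completes the proof. ∎

**Lemma 5.** *Assume (1.1) with $\beta\in\mathcal B(X,C)$.*

(a) *There are $C_1=C_1(C)$ and a statistic $U$, taking values in the powers of two, with $\mathbb P\{\sigma\le U\le C_1\sigma\}\ge1-2e^{-p/2}$.*

(b) *Let $\vartheta\in(0,1]$. There are a finite set $\mathcal V\subset(0,1]$ and $c>0$, depending only on $(C,\vartheta)$, and a randomized statistic $\hat v\in\mathcal V$ such that, whenever $1/C_1\le\sigma\le1$,*
$$\mathbb P\{\sigma^2-\vartheta^2<\hat v\le\sigma^2\}\ge1-e^{-cp}/c.$$

*Proof.* (a) Let $\omega=(\hat b(y),\,y-X\hat b(y))$. Let $\sigma_0$ be its $k$th largest absolute entry, where $k=\lfloor n-p/(2C)\rfloor+1$. By Lemma 4, $\sigma_0>\kappa\sigma$ except with probability $e^{-p}$.

More than $p/(2C)$ of the $k$ largest entries lie outside the support of $(\beta,0)$. When $|z|_2\le2$, Lemma 2(a) therefore gives
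$$\sigma_0^2\,p/(2C)\le\|\omega-(\beta,0)\|_2^2\le2p(26C^2\sigma)^2.$$
Take $U$ to be the least power of two that is at least $\sigma_0/\kappa$, with $U=1$ if $\sigma_0=0$. The claim holds with $C_1=104C^{5/2}/\kappa$.

(b) Use Lemma 3 with $a=\kappa\vartheta$, $\theta=1/(4C)$ and $\bar s=1$. Let $\mathcal V$ consist of the multiples of $\min\{\lambda^2/4,C_1^{-2}\}$ in $(0,1]$. Let $\hat v$ be the least $v\in\mathcal V$ for which
$$\sum_{i\le p+n}W_i(y,v)\le n-3p/(4C),\tag{2.4}$$
or any element of $\mathcal V$ if there is none. For each $v\le\sigma^2$ we may write, on an enlarged probability space,
$$y=x_v+\sqrt v\,z'',\qquad x_v=X\beta+\sqrt{\sigma^2-v}\;z',\tag{2.5}$$
with independent standard Gaussians $z',z''$. We apply Lemma 3 conditionally on $x_v$. Each of the next two statements fails with exponentially small probability.

- If $v\le\sigma^2-\vartheta^2$, Lemmas 4 and 3(a) show that the sum in (2.4) exceeds $n-p/(2C)-p/(8C)$. So (2.4) fails.
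- If $v$ is the largest element of $\mathcal V$ not exceeding $\sigma^2$, then $|x_v-X\beta|_2\le\lambda$. By Lemma 3(b) the sum is at most $\|\beta\|_0+p/(4C)$. So (2.4) holds.

A union bound over $\mathcal V$ completes the proof. ∎

### 2.4 Proof of Theorem 1

We first complete the definition of the filter. Set
$$a=\frac{\varepsilon}{C_1},\qquad\theta=\frac\varepsilon2,\qquad\lambda=\frac{a\theta}{32C^2},\qquad\vartheta=\frac\lambda2,\qquad\bar s=1+\frac{4C_1^2}{\varepsilon^2}.$$
Compute $U$ from $y$, and then $\hat v$ from $y/U$, by Lemma 5. Put $\hat\sigma^2=U^2\hat v$. The statistics in (1.4) are the first $p$ coordinates of
$$W\big(y'_\tau/U,\ \hat v+\hat v^2U^2/\tau^2\big),$$
with $W$ given by Lemma 3 for the parameters $(a,\theta,\bar s)$.

There are boundedly many powers of two $u\in[\sigma,C_1\sigma]$. By Lemma 5(a) and a union bound, it suffices to analyze the procedure with $U$ replaced by each fixed such $u$. The set $\mathcal B(X,C)$ is invariant under positive scaling, so we may divide by $u$ and assume $u=1$ and $1/C_1\le\sigma\le1$. In the same way, Lemma 5(b) lets us replace $\hat v$ by a fixed $v\in\mathcal V$ with $\sigma^2-\vartheta^2<v\le\sigma^2$. Part (b) follows, since $\vartheta^2\le\varepsilon\sigma^2$ and $\varepsilon/(2C_1)\le\tau_*\le\varepsilon$.

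Fix also $\tau$, and use (2.5). Given $x_v$, the vectors $y+\tau w$ and $y-(v/\tau)w$ are jointly Gaussian and uncorrelated, hence independent. The second has law $\mathcal N(x_v,sI)$ with $s=v+v^2/\tau^2\le\bar s$. Moreover, $|x_v-X\beta|_2\le2\vartheta=\lambda$ except with probability $e^{-p/2}$.

Condition on $x_v$ and on the list proposed from $y+\tau w$. By Lemma 3(b), each candidate $S$ satisfies
$$\Big|\sum_{j\in S}W_j-\sum_{j\in S}\chi_a(\beta_j)\Big|\le\varepsilon p/2$$
except with probability $3e^{-c'p}$, where $c'=c'(C,\varepsilon)>0$. Since $a\le\varepsilon\sigma$, the second sum lies between $\mathsf{TD}_\varepsilon(S)$ and $\mathsf{TD}_0(S)$. This gives (1.5). A union bound over the candidates and the boundedly many triples $(u,v,\tau)$ proves (a), for a sufficiently small $c\le c'/2$.

Finally, suppose $\alpha<q$. On the event (1.5), every passing set has $\mathsf{FDP}\le q-\alpha$. Hence $\mathsf{FDR}\le(q-\alpha)+\alpha=q$. ∎

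### 2.5 Extension to a known noise level

When $\sigma$ is known, the data can check whether the decoder has succeeded. Stability then matters only for power.

**Proposition 1.** *Suppose $\sigma$ is known and $\|Xh\|_2\ge\|h\|_2/C$ whenever $\|h\|_0\le2K+p/C$. There is a version of $\widehat{\mathsf{TD}}_{\tau_*}$ for which the upper bound in (1.5), and hence FDR control, holds for every $K$-sparse $\beta$. The lower bound holds if also $\beta\in\mathcal B(X,C)$. The probability and the number of candidates are as in Theorem 1, with a new constant $c(C,\varepsilon)$.*

*Proof.* Rescale so that $\sigma=1$, and use $\hat\sigma=1$. Then $y'_{\tau_*}$ has mean $x=X\beta$ and is independent of $y_{\tau_*}$. Repeat the construction in Lemma 3 with
$$a'=\varepsilon^2/(20C),\qquad\lambda=a'/(32C^3),$$
using least squares over $K$-sparse vectors as the pilot. This pilot satisfies $|b_0-\beta|_2\le2C|y_+-X\beta|_2\le R$ except with probability $e^{-p/2}$.

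Let the circuit output $(\chi_\varepsilon(b_T),\chi_{a'}(b_T))$, and estimate sums of its coordinates to within $\min\{\varepsilon,1/C\}\,p/4$. Use the first block in (1.4) if the estimated total of the second block is at most $K+p/(2C)$. Otherwise set $\widehat{\mathsf{TD}}=0$.

Suppose this check succeeds. Then $b_T$ has at most $K+p/C$ entries exceeding $a'$ in absolute value. Set its other entries to zero and apply the hypothesis on $X$. Together with (2.2), whose proof did not use stability, this shows that $\Delta=|b_T-\beta|_2$ obeys
$$\Delta\le2Ca'+C\sqrt{2\lambda(\lambda+\Delta)}.$$
Hence $\Delta\le4Ca'+4C^2\lambda\le\varepsilon^2/4$. It follows that $\|\chi_\varepsilon(b_T)-\chi_\varepsilon(\beta)\|_1\le\varepsilon p/4$, which gives (1.5).

If $\beta\in\mathcal B(X,C)$, Lemma 2(b) gives $\sum_j\chi_{a'}(b_{T,j})\le K+p/(4C)$, so the check does succeed. ∎

## 3. Comparison with oracles and with other methods

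Both proofs in this section use two standard facts. First, let $\nu$ be a signed measure on $[-1,1]$ with moments $m_l$, and let $\phi$ be the standard normal density. The Hermite expansion and Cauchy–Schwarz give
$$\|\nu*\phi\|_{L^1}\le\Big(\sum_{l\ge0}m_l^2/l!\Big)^{1/2}.\tag{3.1}$$
Second, for $\varrho\le\sigma$ we can generate the response as
$$y=X(\beta+\varrho g)+(\sigma^2I-\varrho^2XX^\top)^{1/2}z,\tag{3.2}$$
with an independent $g\sim\mathcal N(0,I_p)$. Throughout the section $r=\lceil\log p\rceil$, so that $r!\ge p^{10}$ for large $p$.

### 3.1 Comparison with the Bayes oracle

*Proof of Theorem 2.* We propose the Bayes rules of all models in a net, built by moment matching as in [16].

Let $\varrho=1/\log p$. Consider priors supported on $[-\sqrt p,\sqrt p]$ and noise levels in $[\varrho,1/\varrho]$. Cover $[-\sqrt p,\sqrt p]$ by $O(\sqrt p\log p)$ disjoint intervals of length $\varrho$. Restrict a prior to the nonzero points of each interval, map the interval to $[0,1]$, and record the moments of orders $0,\dots,r$ to precision $p^{-4}$. This divides the priors into $\exp(O(\sqrt p\log^3p))$ classes.

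By (3.1), two priors in the same class give laws of $(\mathbf 1\{\beta_j\ne0\},\beta_j+\varrho g_j)$ within total variation $O(p^{-3})$. By (3.2), they give laws of $(\operatorname{supp}\beta,y)$ within $O(p^{-2})$. Rounding the noise level up to a power of $1+1/p$ costs a further $O(p^{-1/2})$. One prior from each class, paired with each rounded noise level, thus forms an $o(1)$-net, simultaneously for all $X$ with $\|X\|_{\rm op}\le1$.

For each model in the net and all $i,k\in\{0,\dots,p\}$, propose a set that maximizes the posterior probability of
$$\{\mathsf{FDP}\le i/p,\ \mathsf{TPP}\ge k/p\}.$$
Let $\varepsilon_p\to0$ so slowly that $c(C,\varepsilon_p)\ge p^{-1/4}$ for large $p$. Then $\alpha\to0$, and the list eventually has at most $e^{cp}$ members. For the finitely many other $p$, propose nothing. Part (a) follows from Theorem 1.

For (b), take $\sigma'>\sigma$, $q'<q$ and $0<t<\Pi(\sigma',q')$. The vector $y_{\tau_*}$ follows (1.1) with noise level $(\sigma^2+\tau_*^2)^{1/2}$, which is eventually below $\sigma'$. By adding noise, we obtain a rule based on $y_{\tau_*}$ that has $\mathsf{FDP}\le q'$ and $\mathsf{TPP}\ge t$ with probability tending to one.

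Since $\pi$ has finite variance, $\mathbb P\{\max_j|\beta_j|>\sqrt p\}\to0$. The law of $(X,\operatorname{supp}\beta,y_{\tau_*})$ is therefore within $o(1)$ of its law under some model in the net. The rule just described succeeds under that model. Hence so does that model's Bayes rule $S_*$ for $i=\lceil q'p\rceil$ and $k=\lfloor tp\rfloor$. Transferring back, $S_*$ has $\mathsf{FDP}\le q'+1/p$ and $\mathsf{TPP}\ge t-1/p$ with probability tending to one under the true model. In particular, $|S_*|$ is of order $p$.

Next, $\#\{j:0<|\beta_j|\le\varepsilon_p\sigma\}=o_P(p)$. Theorem 1, applied conditionally on $(X,\beta)$, gives
$$\widehat{\mathsf{TD}}_{\tau_*}(S_*)\ge\mathsf{TD}_0(S_*)-o_P(p).$$
So $S_*$ passes with probability tending to one. By (1.5) and the choice of $\hat S$, we then have $\mathsf{TD}_0(\hat S)\ge\widehat{\mathsf{TD}}_{\tau_*}(S_*)$. Thus $\mathsf{TPP}\ge t-o_P(1)$. At a continuity point with $\Pi(\sigma,q)>0$, we can take $t$ arbitrarily close to $\Pi(\sigma,q)$. If $\Pi(\sigma,q)=0$, there is nothing to prove. ∎

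### 3.2 A limit on every method

The filter certifies only large sets. A moment-matching argument in the tradition of [22, 8, 10] shows that this restriction belongs to the problem.

**Proposition 2.** *For each $\rho\in(0,1)$ there is $c>0$ such that the following holds for all large $p$ and every design with $n\le(1-\rho)p$. There are a set $S$ with $|S|\ge cp/\log^8p$ and two priors on $\rho p$-sparse vectors whose laws of $y$ are within total variation $1/p$. Under the first, $|\beta_j|\ge\sigma$ for all $j\in S$. Under the second, $\beta_S=0$.*

*Proof.* Take $\sigma=1$, $\theta=\rho/4$ and $m=\lceil cp/\log^8p\rceil$. The projection $P$ onto $\ker X$ has trace at least $\rho p$, so at least $\rho p/2$ of its diagonal entries are at least $\rho/2$. Let $\xi$ carry independent random signs on $2m$ such indices and vanish elsewhere, and put $d=(2/\rho)P\xi$. Each of these indices has $|d_j|\ge1$ with probability at least $1/2$. So some $d\in\ker X$ with $\|d\|_2^2\le8m/\rho^2$ has $|d_j|\ge1$ on a set $S$ of size $m$.

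Under the first prior, $\beta_S=d_S$ and the other coordinates are i.i.d. from $(1-\theta)\delta_0+\theta\,\mathrm{Unif}[-2,2]$. The vector $\beta-d$ gives the same response and vanishes on $S$, but it is not sparse.

For $j\notin S$ with $|d_j|\le\theta/(8r^4)$, define on $[-1,1]$
$$k_j(x)=\sum_{l=1}^r(l+\tfrac12)\,\mathcal P_l(x)\{\mathcal P_l(-d_j)-\mathcal P_l(0)\},$$
where $\mathcal P_l$ is the Legendre polynomial. Then $\delta_0+k_j(x)\,dx$ has the same moments as $\delta_{-d_j}$ up to order $r$. Since $|\mathcal P_l|\le1$ and $|\mathcal P_l'|\le l^2$, we have $|k_j|\le2r^4|d_j|\le\theta/4$. The law of $\beta_j-d_j$ has a continuous part with density $\theta/4$ on $[-1,1]$. Replacing $\delta_{-d_j}$ by $\delta_0+k_j\,dx$ in this law therefore leaves a probability measure, now with mass $1-\theta$ at zero.

Making these replacements defines the second prior. By (3.1) and (3.2), the law of $y$ changes by at most $3p/\sqrt{r!}$. At most $64r^8\|d\|_2^2/\theta^2$ coordinates are left unmodified, and this is at most $\theta p$ for small $c$. Both priors are thus $\rho p$-sparse except with exponentially small probability, and we condition them on this event. ∎

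Suppose all $\rho p$-sparse vectors are stable, as in Lemma 1(b). A valid lower bound for $\mathsf{TD}_0(S)$ is then at most zero with probability at least $1-\alpha-1/p$ under the first prior. So the error $\varepsilon p$ in (1.5) cannot be replaced by $o(p/\log^8p)$.

### 3.3 Other methods

*Fixed designs.* Knockoffs [3], conditional calibration [14] and the FDR estimator of [23] apply to fixed designs when $n>p$; see [25] for recent work on power in the linear model. For $p>n$, Barber and Candès [4] screen variables and then apply knockoffs. Their guarantee holds for any design, but it concerns the coefficients of the screened model. It transfers to the full model when screening retains every signal.

Debiased Lasso methods [18] target the full model. Without structural knowledge of the covariate distribution, they require sparsity of smaller order than $\sqrt n$, a barrier that [7] established for confidence intervals. To our knowledge, Theorem 1 is the first guarantee with nontrivial power for a deterministic design with $p>n$, linear sparsity and no condition on signal strength.

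*Random designs.* Model-X knockoffs and conditional randomization tests [9] allow any $p$ and any response model, but need the law of the covariates. Inference at linear sparsity is also available for Gaussian designs with known covariance [11]. The power of model-X methods in this regime is studied in [27, 28]. Ahn, Lin and Mei [1] give model-X procedures that they conjecture to attain Bayes power for isotropic Gaussian designs.

By Lemma 1(c) and Theorem 2, oracle power is attainable below the Donoho–Tanner curve with a guarantee that holds conditionally on $X$. In exchange, we rely on the linear model (1.1).

*Tools.* The splitting (1.3) comes from [26, 24, 20]. Extrapolating to zero noise is the idea of SIMEX [12]. Deconvolution for sums of functions of single Gaussian means is classical [22, 8], and it was used in [19] to count nonzero means. This corresponds to a circuit with one nonlinear step. The theory of general smooth functionals [21] concerns noise whose total variance is small. Theorem 3 allows any fixed depth, with constant noise in every coordinate.

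## 4. Zero-noise extrapolation

### 4.1 Reversible maps

Write $P_tf(x)=\mathbb Ef(x+\sqrt t\,z)$. A *profile* is a nondecreasing function $L:[0,\infty)\to[1,\infty)$.

**Definition 4.** A map $u$ between Euclidean spaces is *$(L,H)$-reversible* if, for each $t\in[0,H]$, there is an $L(t)$-Lipschitz map $u_t$ with $P_tu_t=u$.

The Gaussian location family is complete, so $P_s$ is injective on Lipschitz maps. Consequently,
$$P_{t-s}u_t=u_s\qquad(0\le s\le t\le H).\tag{4.1}$$

Linear operations preserve reversibility. To estimate $\varphi(u(x))$, one would expand $\varphi$ to order $m$ around a noisy estimate of $u(x)$, and estimate the powers using $m$ independent copies of the data. But making $m$ copies multiplies the noise variance by $m$, which in turn calls for a larger $m$.

We avoid this circularity by expanding repeatedly, at doubling noise levels, in such a way that later expansions do not affect earlier constants. The scheme is suggested by the successive approximations in the abstract Mittag-Leffler theorem.

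**Lemma 6.** *Let $L$ be a profile, let $\varphi$ be bounded and Lipschitz, and let $\eta>0$. There is a profile $L'$ such that for every $H'$ there is $H$ with the following property. For every $(L,H)$-reversible map $u$, in any dimensions, there is an $(L',H')$-reversible map $h$ with*
$$\sup_x\|h(x)-\varphi(u(x))\|_\infty\le\eta.$$

It is essential that $L'$ does not depend on $H'$.

*Proof of Theorem 3.* We prove the following by induction on $i$. For each $\eta>0$ there is a profile $L$ such that, for every $H$ and every circuit of the given type, some $(L,H)$-reversible $h$ satisfies $\sup_x\|h(x)-g_i(x)\|_2\le\eta\sqrt N$.

The identity map is reversible with $L\equiv1$. For a linear step, approximate both inputs to accuracy $\eta/2$, apply the same step to the approximations, and add the profiles.

For a step $g_i=\varphi(g_{i'})$, let $\Lambda\ge1$ bound the Lipschitz constant of $\varphi$. Take the profile $L$ for $g_{i'}$ at accuracy $\eta/(2\Lambda)$. Lemma 6, at accuracy $\eta/2$, supplies $L'$. Given $H'$, it also supplies $H$. Choose an $(L,H)$-reversible approximation $u$ of $g_{i'}$ and take the corresponding $h$. This completes the induction.

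For the last step of the circuit, take $H=s$ and $\hat g=h_s$. ∎

### 4.2 Proof of Lemma 6

*Step 1: Taylor operators.* Convolve $\varphi$ with a narrow Schwartz kernel of integral one whose Fourier transform is supported in $[-\Omega,\Omega]$. For large $\Omega$, the result $f$ satisfies $\|f-\varphi\|_\infty\le\eta/2$. By Bernstein's inequality, $\|f^{(r)}\|_\infty\le B\Omega^r$ for all $r\ge0$, where $B=1\vee\|f\|_\infty$.

Consider the Banach space of smooth functions with finite norm $\sup_r\Omega^{-r}\|f^{(r)}\|_\infty$. On this space, differentiation $\partial$ has norm at most $\Omega$. The operator $e^{d\partial}$ is translation by $d$, and is an isometry. Define the commuting operators
$$Q_m(d)=\sum_{i=0}^m\frac{(-d\partial)^i}{i!},\qquad G_m(d)=e^{d\partial}Q_m(d).$$
Then $G_m(0)=I$ and $G_m'(d)=e^{d\partial}\partial(-d\partial)^m/m!$. Hence both $\|G_m(d)-I\|$ and $\|G_m'(d)\|$ are at most
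$$R_m(d)=\frac{(\Omega|d|)^{m+1}}{(m+1)!}+\Omega\,\frac{(\Omega|d|)^m}{m!}.$$

*Step 2: Choice of the degrees.* We use the standard Gaussian bound
$$\|F(\xi)-\mathbb EF(\xi)\|_{L^r}\le2\Lambda\sqrt{tr}\qquad(r\ge1),\tag{4.2}$$
valid for real $\Lambda$-Lipschitz $F$ and $\xi\sim\mathcal N(0,tI)$.

Put $t_0=0$, $t_l=2^l$ for $l\ge1$, and $\gamma=\min\{1,\eta/(4B)\}$. Call a random variable $d$ *$l$-small* if $\|d\|_{L^r}\le4L(t_l)\sqrt{t_lr}$ for all $r\ge1$. Since $A^mm^{m/2}/m!\to0$ for every constant $A$, we can choose $m_l\ge1$ such that
$$\|R_{m_l}(d)\|_{L^{2^{l+2}}}\le\gamma\,2^{-l}/L(t_l)\quad\text{for every $l$-small }d.$$
These degrees depend only on $(L,\varphi,\eta)$.

Let $d_l$ be $l$-small for each $l$ in a finite set of positive integers, with arbitrary dependence between them. As $\sum_{l\ge1}2^{-l-2}=1/4$, Hölder's inequality gives
$$\Big\|\prod_l\big(1+R_{m_l}(d_l)\big)-1\Big\|_{L^4}\le e^\gamma-1\le2\gamma,\tag{4.3}$$
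$$\Big\|R_{m_i}(d_i)\prod_{l\ne i}\big(1+R_{m_l}(d_l)\big)\Big\|_{L^4}\le\frac{3\cdot2^{-i}}{L(t_i)}.\tag{4.4}$$

*Step 3: Definition of $h$.* Let $\ell(s)$ be the least $\ell\ge1$ with $t_\ell\ge3s$, and put $M_\ell=m_1+\dots+m_\ell$. Given $H'$, set
$$k=\ell(H'),\qquad H=(M_k+1)t_k.$$
For real $v_0,\dots,v_k$, define
$$\Psi(v_0,\dots,v_k)=\Big[\prod_{l=1}^kG_{m_l}(v_l-v_{l-1})\,f\Big](v_0).$$
With independent standard Gaussian vectors $z_l$, let $V_l=u_{t_l}(x+\sqrt{t_l}\,z_l)$, so that $V_0=u(x)$. Define
$$h(x)=\mathbb E\,\Psi(V_0,\dots,V_k),$$
where $\Psi$ acts on each coordinate.

All the $V_l$ have mean $u(x)$. By (4.2), every coordinate of $V_l-V_{l-1}$ is $l$-small. So (4.3) gives $\|h(x)-f(u(x))\|_\infty\le2B\gamma\le\eta/2$. This proves the required approximation.

*Step 4: Reversing $h$.* Fix $s\le H'$ and put $\ell=\ell(s)\le k$. The translations in the first $\ell$ factors of $\Psi$ move the evaluation point from $v_0$ to $v_\ell$. Thus
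$$\Psi=\Big[\prod_{l\le\ell}Q_{m_l}(v_l-v_{l-1})\prod_{l>\ell}G_{m_l}(v_l-v_{l-1})\,f\Big](v_\ell).$$
Expand the first product in the differences $v_l-v_\ell$, $l<\ell$. This writes $\Psi$ as a linear combination of terms $\Phi(v_{l_1},\dots,v_{l_r};v_\ell,\dots,v_k)$, where $0\le r\le M_\ell$, each $l_a<\ell$, and
$$\Phi(v'_1,\dots,v'_r;v_\ell,\dots,v_k)=\prod_{a=1}^r(v'_a-v_\ell)\cdot\Big[\partial^r\prod_{l>\ell}G_{m_l}(v_l-v_{l-1})\,f\Big](v_\ell).$$
The number of terms and their coefficients depend on $\ell$ but not on $k$. It suffices to reverse each term.

Put $t=M_\ell t_\ell$. With fresh independent standard Gaussians $z'_a$, replace $V_{l_a}$ by
$$V'_a=u_{t_{l_a}+t}\big(x+\sqrt{t_{l_a}}\,z_{l_a}+\sqrt t\,z'_a\big).$$
Given the $z_l$, the $V'_a$ are independent, and their means are $V_{l_a}$ by (4.1). Since $\Phi$ is affine in each $v'_a$, its expectation is unchanged.

The arguments of $\Phi$ now have the form $u_{\tau_i}(x+\xi_i)$, where $\tau_i\le H$ and $\xi_i\sim\mathcal N(0,\tau_iI)$. The $\xi_i$ are jointly Gaussian with covariance $\Gamma\otimes I$, where
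$$\Gamma\succeq\operatorname{diag}(t,\dots,t,t_\ell,\dots,t_k).$$
The reciprocals of these diagonal entries sum to at most $M_\ell/t+2/t_\ell=3/t_\ell$. By Cauchy–Schwarz,
$$\Gamma\succeq(t_\ell/3)\,\mathbf 1\mathbf 1^\top\succeq s\,\mathbf 1\mathbf 1^\top.$$
We may therefore write $\xi_i=\sqrt s\,z+\tilde\xi_i$, where the $\tilde\xi_i$ are jointly Gaussian and independent of $z$. Define
$$\tilde V_i(x)=u_{\tau_i}(x+\tilde\xi_i),\qquad F(x)=\mathbb E\,\Phi(\tilde V(x)).$$
Then $P_sF$ is the term of $h$ under consideration.

*Step 5: The Lipschitz constant.* Each $\tilde\xi_i$ has law $\mathcal N(0,(\tau_i-s)I)$. By (4.1), all the $\tilde V_i(x)$ have the same mean $u_s(x)$. By (4.2), the differences entering the factors $G_{m_l}$ of $\Phi$ are therefore still $l$-small. Likewise, the differences in the polynomial factor have moments bounded in terms of $\ell$, uniformly in $x$ and $k$. This also justifies the expectations above.

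Write $A_\ell$ for constants that depend only on $(\ell,L,\varphi,\eta)$. Let $D_i$ be the supremum, over $x$ and over coordinates $j$, of the $L^2$ norm of $\partial_i\Phi$ evaluated at the $j$th coordinates of $\tilde V(x)$. We bound the polynomial factor in $L^4$, and the operator product by (4.3) or (4.4).

For the at most $M_\ell+1$ arguments $v'_1,\dots,v'_r,v_\ell$, this gives $D_i\le A_\ell$. These arguments have $\tau_i\le(M_\ell+1)t_\ell$. For an argument $v_l$ with $l>\ell$, the derivative falls on $G_{m_l}$ or $G_{m_{l+1}}$. So (4.4) gives $D_i\le A_\ell2^{-l}/L(t_l)$, while $\tau_i=t_l$. Altogether,
$$\sum_iL(\tau_i)D_i\le A_\ell,\tag{4.5}$$
whatever the value of $k$.

Take $x,x'$ and a unit vector $b$, and let $x_\theta=x+\theta(x'-x)$. Each curve $\theta\mapsto\tilde V_i(x_\theta)$ is Lipschitz, with speed at most $L(\tau_i)\|x'-x\|_2$. The chain rule and Cauchy–Schwarz give
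$$\begin{aligned}
|\langle b,F(x')-F(x)\rangle|&\le\|x'-x\|_2\sum_iL(\tau_i)\int_0^1\mathbb E\Big(\sum_jb_j^2\,\big[\partial_i\Phi(\tilde V(x_\theta))\big]_j^2\Big)^{1/2}d\theta\\
&\le\|x'-x\|_2\sum_iL(\tau_i)D_i.
\end{aligned}$$
By (4.5), $F$ is $A_\ell$-Lipschitz. Summing over the terms gives a map $h_s$ with $P_sh_s=h$. Its Lipschitz constant is at most a constant $A_{\ell(s)}$ that depends neither on $H'$ nor on the dimensions. Take $L'(s)=1\vee\max_{\ell\le\ell(s)}A_\ell$. ∎

## 5. Discussion

In the proportional regime, stable $\ell_1$ recovery from noiseless data is enough for FDR control from noisy data, with asymptotically optimal power. The same argument estimates $\sigma$ uniformly over stable coefficient vectors. The proof of Lemma 3 also applies to any bounded Lipschitz function in place of $\chi_a$, so it estimates the distribution of effect sizes within a large selected set.

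The main open problem is quantitative. Proposition 2 shows that the tolerance $\varepsilon$ can decay no faster than a power of $1/\log p$. Our construction gives a far slower decay, because its constants compound at every layer. A rate polynomial in $1/\log p$ would be a first step toward a usable method.

We also do not know whether stability can be weakened to identifiability when $\sigma$ is unknown, or in the power statement when $\sigma$ is known. Finally, our results require Gaussian noise and $p=O(n)$. The case in which $p\gg n$ and the sparsity is of order $n/\log(p/n)$ is not covered.
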